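\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fbar}{\overline{\mathbb F}_p}
\newcommand{\RR}{\mathcal L}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Elements of large order in finite fields of small characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\paragraph{Abstract:}We give a deterministic algorithm which, for a fixed prime $p$ and every $n\ge 2$, finds in polynomial time an element of $\F_{p^n}$ of multiplicative order at least $\exp(cn^{1/6})$. Bounds of the shape $\exp(n^\delta)$ were known only under arithmetic conditions on $n$. For general $n$ the best bound had the shape $\exp(c(\log n)^2/\log\log n)$ and depended on a conjecture of Gao. Our result is unconditional. With a smaller exponent it holds uniformly in $p$, in time polynomial in $p$ and $n$. For fixed $p$ the element is the norm of a value of a rational function on an elliptic curve or an abelian surface, and we bound its order by Stepanov's method.

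\section{Introduction}
\paragraph{Main results.} Let $p$ be a prime and $n$ a positive integer. We write $\ord(y)$ for the multiplicative order of $y\in\F_{p^n}^*$. No polynomial time algorithm is known to find a generator of $\F_{p^n}^*$, even for $p=2$. Shoup \cite{Sho92} and Shparlinski \cite{Shp} construct a set of size $(pn)^{O(1)}$ which contains a generator, but the known way of recognising it requires the factorisation of $p^n-1$. The algorithm of Huang and Narayanan \cite{HN} is heuristic. This leads to the \emph{high order element problem}: given the field, find in polynomial time a single element whose order is provably large \cite{Gao,Che05,CGW}.

Orders of size $\exp(n^\delta)$ have been reached for special degrees. Von zur Gathen and Shparlinski \cite{GS98} obtain $\exp(c\sqrt n)$ from Gauss periods if $2n+1$ is a prime with primitive root $p$; see also \cite{ASV}. Bounds at least as strong hold for extensions defined by binomials \cite{Che05,Pop25} and for $n=(p^e-1)/(p-1)$ \cite{CGW}. Voloch \cite{Vol} treats fields which are generated by an element of order less than $n^{2-\epsilon}$. Other constructions are allowed to change the degree \cite{GS99,Che07}.

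For arbitrary $n$ much less is known. For fixed $p$, Gao \cite{Gao} obtains the order
$$\exp\left(c\,\frac{(\log n)^2}{\log\log n}\right),$$
provided that a certain polynomial of degree at most $2\log_pn$ exists. He conjectures that it always does. The refinements of Conflitti \cite{Con} and Popovych \cite{Pop14} use the same construction and give bounds of the same shape.

We reach $\exp(n^\delta)$ in every degree, without any hypothesis. The field is given by an irreducible polynomial of degree $n$ over $\F_p$. Such a polynomial can itself be found deterministically in time $(pn)^{O(1)}$ \cite{Sho90}.

\begin{theorem}\label{thm:main}Let $c=1/400000$. There is a deterministic algorithm which, given $\F_{p^n}$ with $n\ge2$, computes in time $(pn)^{O(1)}$ an element $y\in\F_{p^n}^*$ such that $$\ord(y)\ge p^{\,cn^{1/6}/\sqrt p}.$$\end{theorem}

This applies to the extensions of any fixed finite field, since $\F_{q^n}=\F_{p^{en}}$ for $q=p^e$. The bound deteriorates as $p$ approaches $n^{1/3}$. A second argument covers larger $p$, at the price of a very small exponent.

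\begin{theorem}\label{thm:unif}There are absolute constants $\delta>0$ and $n_0$ and a deterministic algorithm which, given $\F_{p^n}$ with $p$ arbitrary and $n\ge n_0$, computes in time $(pn)^{O(1)}$ an element of order at least $\exp(n^\delta)$.\end{theorem}

We do not obtain a generator, and the exponent $1/6$ is below the exponent $1/2$ known for special degrees. The algorithms are polynomial in $p$ rather than in $\log p$, and they are not practical.

To describe the element in Theorem \ref{thm:main} we need some more notation. Let $Q=p^k\ge2500$. Let $C$ be a curve of genus $g\in\{1,2\}$ over $\F_Q$, given by a Weierstrass equation, whose Jacobian $A$ is geometrically simple. For $g=1$ we identify $C$ with $A$. Let $x:C\to\mathbb P^1$ be the coordinate of degree two and $\kappa$ its polar divisor. Fix a monic irreducible cubic $\vartheta\in\F_Q[X]$ and define $f\in\F_Q(A)$ by
$$f(R)=\vartheta(x(R))\quad\text{if }g=1,\qquad f([R_1+R_2-\kappa])=\vartheta(x(R_1))\,\vartheta(x(R_2))\quad\text{if }g=2.$$
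Let $\phi$ be the Frobenius endomorphism of $A$ over $\F_Q$ and let $t\in A(\F_Q)$ have order $N$. By Lemma \ref{lem:P} there is a point $P$ outside the divisor of $f$ such that $\phi(P)=P+t$. Then $z=f(P)$ lies in $\F_{Q^N}^*$.

\begin{theorem}\label{thm:digits}With this notation the following holds.
\begin{enumerate}
\item[(i)] Every positive multiple of $\ord(z)$ which is prime to $p$ and less than $Q^{N-1}$ has at least $N^{1/g}/(4000\sqrt Q)$ nonzero digits in base $Q$.
\item[(ii)] The norm $y=z^{(Q^N-1)/(p^N-1)}\in\F_{p^N}$ satisfies
$$\log_p\ord(y)\ge\frac{N^{1/g}}{4000\sqrt Q}-2k-1.$$
\end{enumerate}\end{theorem}

\paragraph{Overview of the proofs.}Consider first the order of $z$ when $g=1$. The conjugates of $z$ are $z^{Q^a}=f(P+at)$. Suppose that $\ord(z)<2^m$ with $m\le N$. By the pigeonhole principle, $m$ of the conjugates satisfy a nontrivial multiplicative relation with exponents in $\{0,\pm1\}$. The corresponding product of translates of $f$ is nonconstant and has degree at most $6m$. It takes the value $1$ at all $N$ points $P+at$, so $m\ge N/6$.

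Thus $z$ has very large order, but it lies in the wrong field. A point of order $N$ exists only if $k\gg\log N/\log p$, so we have to descend from $\F_{p^{kN}}$ to $\F_{p^N}$. A relation for the norm involves exponents of size comparable to $Q$, and then the degree count gives nothing.

What survives is sparsity. If $y$ has order $r$, then $r(1+p^N+\dots+p^{(k-1)N})$ is a multiple of $\ord(z)$ with only about $s=\log_pr+2k$ nonzero digits in base $Q$. Its small multiples give many functions which equal $1$ on $P+\langle t\rangle$. Their degrees are large, but their zeros and poles lie on only $O(s)$ divisors, so their logarithmic derivatives have small degree. Stepanov's method produces a combination which vanishes to order about $\sqrt Q$ on $P+\langle t\rangle$.

In small characteristic the difficulty is to show that such a combination is not zero. We can prescribe the lowest digit of each multiple, and hence the order of each function along a fixed divisor. So a valuation separates the terms.

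The resulting bound is useful when $N^{1/g}$ is much larger than $\sqrt Q$. To guarantee an elliptic curve with a point of order $n$ one needs $Q$ of size $n^2$, which just fails. For abelian surfaces $Q$ of size $n^{2/3}$ suffices, and then $\sqrt{n/Q}$ has size $n^{1/6}$. If the surface splits, one of its elliptic factors does equally well.

For Theorem \ref{thm:unif} we may assume $p>n^{1/4}$. Then an abelian variety of bounded dimension over $\F_p$ itself has a suitable point. No norm is needed, and we extend the first argument above to higher dimension.

Several ingredients come from earlier work. Models of finite fields in which Frobenius acts by translation on an algebraic group are due to Couveignes and Lercier \cite{CL08,CL09}. Turning a small order into a short relation whose solutions are counted by a degree is the method of \cite{GS98} and \cite{Vol}, and of \cite{Sch} for counting torsion points. Stepanov's method and related Wronskian arguments were applied to multiplicative subgroups and $S$-units in \cite{HBK} and \cite{CZ}, with bounds that are strong when $p$ is large. Lemma \ref{lem:mult} is a Seshadri estimate of a known kind \cite{Ste,FG}, and Lemma \ref{lem:zero} is a simple case of the zero estimates on group varieties \cite{Phi}. We include proofs of both.

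\paragraph{Organisation of the article}
Section \ref{sec:theta} collects the geometry that we need. In section \ref{sec:rel} we turn a sparse multiple of $\ord(z)$ into many independent functions, and in section \ref{sec:aux} we prove Theorem \ref{thm:digits}. Section \ref{sec:exist} provides the curve $C$ for a given $n$. Theorems \ref{thm:main} and \ref{thm:unif} are proved in sections \ref{sec:alg} and \ref{sec:large}. The appendix deduces from the work of Deligne and Howe that the groups of rational points can be taken to be cyclic.

\section{Notation}
Points, divisors and rational functions are taken over $\Fbar$ unless another field is specified. When we say that a point lies on a divisor we refer to its support. We write $D\equiv D'$ for numerical equivalence. The space $\RR(D)$ consists of $0$ and the rational functions $w$ with $\dv(w)+D\ge0$. On an abelian variety $\tau_\gamma$ denotes translation by $\gamma$, and $Y+\gamma$ is the image of a subset $Y$ under $\tau_\gamma$.

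In sections \ref{sec:theta} to \ref{sec:aux} we keep the notation of Theorem \ref{thm:digits} and put $\Gamma=\langle t\rangle$. A \emph{theta divisor} is a point of $A$ if $g=1$, and a translate of an Abel--Jacobi image of $C$ if $g=2$. Theta divisors are smooth and irreducible and have trivial stabiliser. They all have the same numerical class $\Theta$, and $\Theta^2=2$ if $g=2$. By the Riemann--Roch theorem we have
\begin{equation}\label{eq:RR}\dim\RR(D)=d^g\quad\text{if }D\equiv d\Theta\text{ and }d\ge1.\end{equation}
Let $H$ be the sum of the divisor of zeros and the divisor of poles of $f$. For $a\in\Z/N\Z$ we put $f_a=f\circ\tau_{at}$ and $H_a=\tau_{at}^*H$.

\section{Theta divisors and finite subgroups}\label{sec:theta}
We first describe $H$ and find the point $P$. Then we bound the multiplicity which a divisor can have along $P+\Gamma$.

\begin{lemma}\label{lem:H}The divisor $H$ is a sum of $12$ theta divisors. It has a component $Z$ which is not a component of $\tau_\gamma^*H$ for any nonzero $\gamma\in A(\F_Q)$.\end{lemma}
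\begin{proof}The function $\vartheta\circ x$ has six zeros and six poles on $C$, counted with multiplicity. If $g=1$, the origin is its only pole and no zero is rational over $\F_Q$. So we can take the origin for $Z$.

Let $g=2$. For $R\in C$ consider the theta divisor $\Theta_R=\{[R+R'-\kappa]:R'\in C\}$. Since $\mathrm{Sym}^2C\to A$ is birational, we have $\dv(f)=\sum_R\ord_R(\vartheta\circ x)\Theta_R$. This proves the first claim.

Take $Z=\Theta_R$ with $\vartheta(x(R))=0$, and suppose that $Z+\gamma=\Theta_{R'}$ for a nonzero $\gamma\in A(\F_Q)$. Then $\gamma=[R'-R]=[R'+\bar R-\kappa]$, where $\bar R$ is the hyperelliptic conjugate of $R$. As $\gamma\ne0$, the divisor $R'+\bar R$ is the only effective divisor in its class. Hence it is stable under Frobenius, and $x(R)=x(\bar R)\in\F_{Q^2}$. This is impossible for a root of $\vartheta$.\end{proof}

We fix such a component $Z$.

\begin{lemma}\label{lem:sidon}Let $g=2$ and let $G<A$ be a finite subgroup. Then a theta divisor contains at most $2\sqrt{\#G}$ points of any coset of $G$.\end{lemma}
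\begin{proof}Suppose that the theta divisor $D$ contains $m\ge2$ such points. For $\gamma\ne0$ the set $D\cap(D+\gamma)$ has at most $\Theta^2=2$ elements. Counting ordered pairs of distinct points by their difference gives $m^2/2\le m(m-1)\le2\#G$.\end{proof}

\begin{lemma}\label{lem:P}There is a point $P\notin H$ with $\phi(P)=P+t$. For any such point the coset $P+\Gamma$ does not meet $H$, and $z=f(P)$ satisfies $f(P+at)=z^{Q^a}$ for all $a\ge0$. In particular $z\in\F_{Q^N}^*$.\end{lemma}
\begin{proof}Since $\phi-1$ is an isogeny, the solutions of $\phi(P)=P+t$ form a coset of $A(\F_Q)$. This group has at least $(\sqrt Q-1)^{2g}\ge49^2$ elements. At most $12$ solutions lie on $H$ if $g=1$, and at most $24\sqrt{\#A(\F_Q)}$ if $g=2$. So some solution is not on $H$. The other claims follow from $P+at=\phi^a(P)$, because $f$ and $H$ are defined over $\F_Q$.\end{proof}

\begin{lemma}\label{lem:mult}Let $G\equiv d\Theta$ be an effective divisor which has multiplicity at least $M$ at every point of $P+\Gamma$. Then $d\ge MN^{1/g}/2$.\end{lemma}
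\begin{proof}For $g=1$ we even have $d\ge MN$. Let $g=2$, let $Y\subset A$ be an irreducible curve and let $\sigma$ be the sum of its multiplicities at the points of $P+\Gamma$. We claim that
\begin{equation}\label{eq:sesh}\sigma\le\sqrt N\,(Y\cdot\Theta).\end{equation}
Summing over the components of $G$ then gives $MN\le2d\sqrt N$, as desired.

Let $e$ be the order of the stabiliser of $Y$ in $\Gamma$, and let $Y'$ be the sum of the $N/e$ distinct translates of $Y$ by $\Gamma$. Then $Y'$ is reduced and has multiplicity $\mu=\sigma/e$ at each point of $P+\Gamma$. There is nothing to prove if $\mu=0$.

Suppose that $\mu\ge2$. By adjunction $\chi(\mathcal O_{Y'})=-Y'^2/2$. The normalisation of $Y'$ has $\chi\le0$, because $A$ contains no rational curve. A point of multiplicity $\mu$ contributes at least $\mu(\mu-1)/2$ to the difference of the two Euler characteristics. Together with the Hodge index theorem this yields
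$$\frac{N\mu^2}{2}\le N\mu(\mu-1)\le Y'^2\le\frac{(Y'\cdot\Theta)^2}{2}=\frac{N^2(Y\cdot\Theta)^2}{2e^2},$$
which is \eqref{eq:sesh}.

Suppose that $\mu=1$, so that $\sigma=e\le N$. We have $Y^2>0$, since otherwise $Y$ would be a smooth curve of genus one on the simple surface $A$. The curve $Y$ is a pull-back under an \'etale isogeny of degree $e$, so $e$ divides $Y^2$. Hence $e\le Y^2\le(Y\cdot\Theta)^2$, and \eqref{eq:sesh} holds again.\end{proof}

\section{Multiplicative relations}\label{sec:rel}
In this section we assume that Theorem \ref{thm:digits}(i) fails. So $E<Q^{N-1}$ is a positive multiple of $\ord(z)$, prime to $p$, and the number $s$ of its nonzero digits in base $Q$ satisfies
\begin{equation}\label{eq:s}1\le s<\frac{N^{1/g}}{4000\sqrt Q}.\end{equation}
Since $N^{1/g}\le(\sqrt Q+1)^2\le4Q$, we have $s\le Q$.

\begin{lemma}\label{lem:rel}There is a set $S\subset\Z/N\Z$ with $0\in S$ and $\#S\le2s$ which has the following property. For every integer $0\le\alpha<sQ$ there is a function
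$$u_\alpha=f_0^\alpha\prod_{a\in S\setminus\{0\}}f_a^{c_a},\qquad c_a=c_a(\alpha)\in\Z,\quad|c_a|\le Q,$$
which equals $1$ on $P+\Gamma$.\end{lemma}
\begin{proof}Let $S'\subset\{0,\dots,N-2\}$ be the set of positions of the nonzero digits of $E$. It contains $0$ because $p\nmid E$. Put $S=S'\cup(S'+1)\subset\{0,\dots,N-1\}$.

Choose $0\le b<Q$ with $bE\equiv\alpha\pmod Q$. Multiplication by $b$ lengthens each maximal run of nonzero digits of $E$ by at most one position, and distinct runs are separated by a zero. Hence $bE=\sum_{a\in S}d_aQ^a$ with $0\le d_a<Q$. We have $\alpha=d_0+Q\lfloor\alpha/Q\rfloor$. Put $c_0=\alpha$, $c_1=d_1-\lfloor\alpha/Q\rfloor$ and $c_a=d_a$ for $a\ge2$. Then $\sum_{a\in S}c_aQ^a=bE$, and $|c_a|\le Q$ for $a\ne0$. By Lemma \ref{lem:P} we find $u_\alpha(P+it)=z^{Q^ibE}=1$ for all $i\ge0$.\end{proof}

Let $m=\ord_Z(f)\ne0$. By Lemma \ref{lem:H} we have $\ord_Z(u_\alpha)=m\alpha$. On a curve this is enough to separate the functions $u_\alpha$. On a surface we need a second parameter, which comes from a translate.

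\begin{lemma}\label{lem:xi}Let $g=2$. There are a nonzero $\gamma\in\Gamma$ and a point $\xi\in Z\cap\tau_\gamma^*Z$ such that, in a neighbourhood of $\xi$, we have
$$\dv(u_\alpha)=m\alpha Z\quad\text{and}\quad\dv(u_\alpha\circ\tau_\gamma)=m\alpha\,\tau_\gamma^*Z\quad\text{for all }0\le\alpha<sQ.$$\end{lemma}
\begin{proof}Let $W$ be the set of points of $Z$ which lie on a component of $\sum_{a\in S}H_a$ other than $Z$. There are at most $24s$ such components, so $\#W\le48s$. By Lemma \ref{lem:sidon} there are at most $192s\sqrt N$ elements $\gamma\in\Gamma$ such that $w+\gamma\in Z$ or $w-\gamma\in Z$ for some $w\in W$. By \eqref{eq:s} we have $1+192s\sqrt N<N$. So we can choose a nonzero $\gamma\in\Gamma$ which is not of this kind.

Since $\Theta^2>0$, there is a point $\xi$ with $\xi\in Z$ and $\xi+\gamma\in Z$. By the choice of $\gamma$ neither of these two points is in $W$. Hence $\dv(u_\alpha)=m\alpha Z$ near both of them, which is the claim.\end{proof}

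If $g=1$ we let $\xi$ be the point $Z$. In both cases we fix a theta divisor $D$ which avoids the finite set $\{\xi\}\cup(P+\Gamma)$.

\begin{definition}For an integer $K\ge1$ let $\mathcal U_K$ be the family of the functions $u_\alpha$ if $g=1$, and of the functions $u_\alpha\cdot(u_\beta\circ\tau_\gamma)$ if $g=2$. Here $\alpha$ and $\beta$ run through the multiples of $3K$ in $[0,sQ)$.\end{definition}

\begin{proposition}\label{prop:U}The family $\mathcal U_K$ has at least $(sQ/3K)^g$ members, and each of them equals $1$ on $P+\Gamma$. Moreover:
\begin{enumerate}
\item[(i)] There is a sum $\Sigma$ of at most $48s$ theta divisors which contains all zeros and poles of all $u\in\mathcal U_K$.
\item[(ii)] There is a sum $\Pi$ of at most $72sQ$ theta divisors such that $\mathcal U_K\subset\RR(\Pi)$.
\item[(iii)] If the functions $w_u\in\RR(KD)$ are not all zero, then $\sum_{u\in\mathcal U_K}w_uu\ne0$.
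\end{enumerate}\end{proposition}
\begin{proof}The first sentence is clear. For $g=1$ take $\Sigma=\sum_{a\in S}H_a$ and $\Pi=sQH_0+Q\sum_{a\in S}H_a$. For $g=2$ add to each of these its pull-back under $\tau_\gamma$. This gives (i) and (ii).

For (iii) let first $g=2$. For a nonzero rational function $w$ write $\dv(w)=\mu Z+D'$, where $Z$ does not occur in $D'$. Put
$$\nu(w)=\big(\mu,\,i_\xi(D',Z)\big),$$
where $i_\xi$ is the local intersection number at $\xi$. If $\varpi$ is a local equation of $Z$ at $\xi$, the second entry is the order at $\xi$ of $(w/\varpi^\mu)|_Z$. Therefore $\nu$ is a valuation with values in $\Z^2$, ordered lexicographically.

Let $w\in\RR(KD)$ be nonzero. Then $\mu\ge0$, and $D'+KD\equiv(K-\mu)\Theta$ is effective and does not contain $Z$. As $\xi\notin D$, we get $\nu(w)\in[0,K]\times[0,2K]$. On the other hand Lemma \ref{lem:xi} gives
$$\nu\big(u_\alpha\cdot(u_\beta\circ\tau_\gamma)\big)=(m\alpha,\,mi\beta),\qquad\text{where }i=i_\xi(\tau_\gamma^*Z,Z)\ge1.$$
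For two different pairs $(\alpha,\beta)$ these vectors differ by at least $3K$ in some entry. So the nonzero terms $w_uu$ have distinct valuations, and their sum is not zero.

For $g=1$ the same argument applies to $\nu=\ord_Z$. Indeed $\nu(w)\in[0,K]$ and $\nu(u_\alpha)=m\alpha$.\end{proof}

\section{The auxiliary function}\label{sec:aux}
We need vanishing to an order which may be much larger than $p$. So we work with truncated Taylor expansions instead of iterated derivatives.

\begin{definition}Let $M\ge1$, let $\mathfrak m$ be the maximal ideal of $\mathcal O_{A,0}$ and put $\Lambda=\mathcal O_{A,0}/\mathfrak m^M$. The addition morphism $A\times\mathrm{Spec}\,\Lambda\to A$ is the identity on underlying spaces. We denote the induced ring homomorphism by
$$J:\Fbar(A)\to\Fbar(A)\otimes\Lambda.$$
We fix a basis of $\Lambda$. An element of the right hand side then has $\dim\Lambda\le M^g$ coordinates, which are rational functions on $A$.\end{definition}

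If $w$ is regular on an open set, so are the coordinates of $J(w)$. For a point $R$ of this set, $J(w)(R)$ is the class of $w\circ\tau_R$ in $\Lambda$. Hence $w$ vanishes to order at least $M$ at $R$ if and only if $J(w)(R)=0$.

\begin{lemma}\label{lem:jet}Let $w$ be a nonzero rational function. The coordinates of $J(w)/w$ have poles only along components of $\dv(w)$, and these poles have order less than $M$.\end{lemma}
\begin{proof}Let $\mathcal O$ be the local ring of a prime divisor and $\varpi$ a uniformiser. If $w$ is a unit of $\mathcal O$, then $J(w)/w$ is a unit of $\mathcal O\otimes\Lambda$. Next we have $J(\varpi)=\varpi+\eta$ with $\eta\in\mathcal O\otimes\mathfrak m\Lambda$, so $\eta^M=0$. For every $e\in\Z$ we obtain
$$\frac{J(\varpi^e)}{\varpi^e}=\sum_{i=0}^{M-1}\binom ei\frac{\eta^i}{\varpi^i}.$$
The lemma follows since $J$ is multiplicative.\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:digits}]Assume that (i) fails, and use the notation of section \ref{sec:rel}. Put
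$$M=\lfloor\sqrt Q/13\rfloor\quad\text{and}\quad K=sM.$$
Then $M\ge\sqrt Q/26$ and $Q>150M^2$. We look for $w_u\in\RR(KD)$, not all zero, such that
\begin{equation}\label{eq:system}\sum_{u\in\mathcal U_K}J(w_u)\frac{J(u)}{u}=0.\end{equation}
By \eqref{eq:RR} this is a linear system over $\Fbar$ in at least $K^g(Q/3M)^g$ unknowns.

The coordinates of $J(w_u)$ are regular outside $D$, so they lie in $\RR((K+M)D)$ by Lemma \ref{lem:jet}. By the same lemma the coordinates of $J(u)/u$ lie in $\RR(M\Sigma)$. Hence each coordinate of the left hand side of \eqref{eq:system} lies in $\RR((K+M)D+M\Sigma)$. Since $K+M+48sM\le50K$, this space has dimension at most $(50K)^g$. So \eqref{eq:system} amounts to at most $M^g(50K)^g$ equations. As $Q/3M>50M$, it has a nontrivial solution.

Put $\Psi=\sum_uw_uu$. This function is not zero by Proposition \ref{prop:U}(iii). Let $R\in P+\Gamma$. All $w_u$ and $u$ are regular at $R$, and $u(R)=1$. Evaluating \eqref{eq:system} at $R$ therefore gives $J(\Psi)(R)=0$. So the effective divisor $\dv(\Psi)+KD+\Pi$ has multiplicity at least $M$ at every point of $P+\Gamma$. Its class is $d\Theta$ with $d\le K+72sQ\le73sQ$. Lemma \ref{lem:mult} yields
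$$73sQ\ge\frac{MN^{1/g}}2\ge\frac{\sqrt Q\,N^{1/g}}{52}.$$
Since $73\cdot52<4000$, this contradicts \eqref{eq:s}. Thus (i) holds.

For (ii) let $r=\ord(y)$ and let $\ell$ be the integer with $p^{\ell-1}\le r<p^\ell$. If $\ell>N-k$, then $\log_pr\ge N-k$ and we are done. Otherwise consider
$$E=r\,\frac{Q^N-1}{p^N-1}=\sum_{i=0}^{k-1}rp^{iN}.$$
This is a multiple of $\ord(z)$ which is prime to $p$. Its nonzero digits in base $p$ lie in $k$ disjoint blocks of length $\ell$, and $E<p^{(k-1)N+\ell}\le Q^{N-1}$. Each block meets at most $\ell/k+2$ digits in base $Q$. So (i) gives $\ell+2k\ge N^{1/g}/(4000\sqrt Q)$, and (ii) follows.\end{proof}

\section{Points of prescribed order}\label{sec:exist}
We now find a curve for each $n$. An \emph{ordinary Weil polynomial} over $\F_Q$ is the characteristic polynomial of Frobenius of an ordinary abelian variety. We use two known facts.

First let $h\in\Z[X]$ be monic of even degree, with non-real roots of absolute value $\sqrt Q$ and with middle coefficient prime to $p$. By Honda--Tate theory $h$ is an ordinary Weil polynomial, and the irreducible factors of an ordinary Weil polynomial are again ordinary Weil polynomials \cite[Section 3]{How}.

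Second let $h=X^4+aX^3+bX^2+aQX+Q^2$ be an irreducible ordinary Weil polynomial. By a theorem of Howe and Zhu \cite[Theorem 6]{HZ}, the corresponding surfaces are geometrically simple unless
\begin{equation}\label{eq:exc}a=0\quad\text{or}\quad b\in\{a^2-Q,\ a^2/2,\ Q+a^2/3\}.\end{equation}

\begin{lemma}\label{lem:weil}Let $Q\ge2500n^{2/3}$. There is an ordinary Weil polynomial $h=X^4+aX^3+bX^2+aQX+Q^2$ such that $n\mid h(1)$ and \eqref{eq:exc} does not hold.\end{lemma}
\begin{proof}Let $m$ be the least multiple of $n$ with $m\ge Q^2+1+4(Q+1)$. Write
$$m=Q^2+1+a_0(Q+1)+b_0\quad\text{with}\quad-3Q/2<b_0\le-Q/2+1.$$
Then $5\le a_0\le6+n/Q\le\sqrt Q/4$. For $i=0,1,2$ put $a_i=a_0-i$ and $b_i=b_0+i(Q+1)$, and let $h_i$ be the corresponding quartic. We have $h_i(1)=m$ and
\begin{equation}\label{eq:bi}(i-3/2)Q<b_i\le(i-1/2)Q+3.\end{equation}
Further $h_i=X^2\psi_i(X+Q/X)$ with $\psi_i=X^2+a_iX+b_i-2Q$. We have $\psi_i(0)<0$ and $\psi_i(\pm2\sqrt Q)=2Q+b_i\pm2a_i\sqrt Q>0$. So the roots of $\psi_i$ lie in $(-2\sqrt Q,2\sqrt Q)$, and those of $h_i$ are non-real of absolute value $\sqrt Q$.

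Call $i$ exceptional if $(a_i,b_i)$ satisfies \eqref{eq:exc}. The three values of $b$ in \eqref{eq:exc} are within $Q/16$ of $-Q$, $0$ and $Q$. By \eqref{eq:bi}, the indices $0$, $1$ and $2$ can therefore be exceptional only if $b_0+Q$ equals
$$a_0^2,\qquad\frac{(a_0-1)^2}2-1\qquad\text{and}\qquad\frac{(a_0-2)^2}3-2$$
respectively. These numbers are strictly decreasing, so at most one index is exceptional.

If two of the $b_i$ are prime to $p$, we are done. Since $b_i\equiv b_0+i\pmod p$, the only other case is that $p=2$ and $b_1$ is odd. Then $a_1^2\ne2b_1$, so the index $1$ is not exceptional and we take $h=h_1$.\end{proof}

\begin{proposition}\label{prop:curve}Let $Q\ge2500n^{2/3}$. There is a curve of genus $g\in\{1,2\}$ over $\F_Q$ whose Jacobian is geometrically simple and has a rational point of order $N$, where $N\mid n$ and $N^{1/g}\ge\sqrt n$. Its Weil polynomial can be taken to be an irreducible factor of the polynomial $h$ of Lemma \ref{lem:weil}.\end{proposition}
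\begin{proof}Suppose that $h$ is irreducible. Then it belongs to geometrically simple surfaces. By Lemma \ref{lem:jac} one of them is a Jacobian whose group of rational points is cyclic of order $h(1)$. We take $N=n$.

Otherwise $h=h'h''$ with two irreducible quadratic ordinary Weil polynomials. Since $n\mid h'(1)h''(1)$, we may assume that $N=\gcd(n,h'(1))\ge\sqrt n$. By Lemma \ref{lem:cyclic} there is an elliptic curve with Weil polynomial $h'$ whose group of rational points is cyclic of order $h'(1)$.\end{proof}

\section{The algorithm}\label{sec:alg}
As $Q$ will be polynomial in $p$ and $n$, we can find the curve and the point $t$ by exhaustive search. For the remaining steps we use two standard deterministic algorithms.
\begin{enumerate}
\item[(a)] A polynomial of degree $d$ over $\F_{p^e}$ can be factored in time $(ped)^{O(1)}$ \cite{Ber}.
\item[(b)] Consider a first order formula with a bounded number of variables, built from a bounded number of polynomials over $\F_Q$ of degree at most $d$. A quantifier free formula which is equivalent to it over $\Fbar$ can be computed in time $(dQ)^{O(1)}$ \cite{Hei,CG}.
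\end{enumerate}

\begin{lemma}\label{lem:compute}Fix a scheme $\mathcal S$ of finite type over $\Z$, a projective abelian scheme $\mathcal A\to\mathcal S$ and a constructible set $\mathcal G\subset\mathcal A\times\mathbb A^1$. Let $A$ and $G$ be their fibres at a given point of $\mathcal S(\F_Q)$. Assume that $G$ is the graph of a function $f$ on a subset $U\subset A$. Then in time $Q^{O(1)}$ we can list all $t\in A(\F_Q)$ with their orders, and compute for each $t$ the minimal polynomials over $\F_Q$ of the elements of
$$\{f(P):P\in U,\ \phi(P)=P+t\}.$$\end{lemma}
\begin{proof}On the members of a finite affine cover of $\mathcal S$, the scheme $\mathcal A$, the graph of its addition and the set $\mathcal G$ are described by finitely many polynomials with integer coefficients. They do not depend on $Q$ and are part of the algorithm. So we can tabulate the group $A(\F_Q)$ by exhaustive search.

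The map $\phi$ raises the coordinates to the power $Q$. Hence the displayed set is defined by a formula as in (b), with $d=O(Q)$ and one free variable. We eliminate the quantifiers. The set is finite, so each of its elements is a root of one of the nonzero polynomials in the resulting formula. We factor these by (a) and test one root of each factor.\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]Let $Q=p^k$ be the least power of $p$ with $Q\ge2500n^{2/3}$. Then $Q<2500pn^{2/3}$. Put $\rho=cn^{1/6}/\sqrt p$.

Suppose first that $\rho<2k+1$. Let $B=\min\{pQ^2,p^n-1\}$, so that $B\ge p^\rho$. The group $\F_{p^n}^*$ has an element of order at least $B$, and fewer than $B^2$ of its elements have order less than $B$. We run through the group and compute the first $B$ powers of each element until we meet one of order at least $B$. This takes time $(pn)^{O(1)}$.

Now suppose that $\rho\ge2k+1$. We construct $\F_Q$, $\F_{Q^2}$ and $\vartheta$ by exhaustive search, and compute $h$ as in Lemma \ref{lem:weil}. For $g=1,2$, the smooth Weierstrass equations of genus $g$ together with a monic cubic are parametrised by a scheme of finite type over $\Z$. The Jacobians form a projective abelian scheme over it, and the graphs of $f$ on $A\setminus H$ form a constructible set. So Lemma \ref{lem:compute} applies.

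We run through the $Q^{O(1)}$ equations over $\F_Q$ and compute their Weil polynomials by counting points over $\F_Q$ and $\F_{Q^2}$. We stop at a curve whose Weil polynomial is an irreducible factor of $h$ and whose Jacobian has a rational point $t$ of order $N$ with $N\mid n$ and $N^{1/g}\ge\sqrt n$. It exists by Proposition \ref{prop:curve}, and its Jacobian is geometrically simple by the choice of $h$.

By Lemmas \ref{lem:P} and \ref{lem:compute} we obtain the minimal polynomial of a value $z=f(P)$ as in Theorem \ref{thm:digits}. In $\F_Q(z)$ we compute $y=z^{(Q^N-1)/(p^N-1)}$ by repeated squaring, and then its minimal polynomial over $\F_p$. Since $N\mid n$, this polynomial has a root in the given model of $\F_{p^n}$. We find one by (a) and return it. It has the same order as $y$, and Theorem \ref{thm:digits}(ii) gives
$$\log_p\ord(y)\ge\frac{\sqrt n}{4000\cdot50\sqrt p\,n^{1/3}}-2k-1=2\rho-2k-1\ge\rho.\qedhere$$\end{proof}

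\section{Larger characteristic}\label{sec:large}
In this section $A\subset\mathbb P^r$ is an abelian variety of any dimension $g\ge1$ over $\F_p$, and $\phi$ is its Frobenius endomorphism over $\F_p$. Again $t\in A(\F_p)$ has order $N$, and $\Gamma=\langle t\rangle$. We do not assume that $A$ is simple. Instead we pass to a subvariety in which $\Gamma$ is well distributed.

\begin{definition}For an abelian subvariety $B\subset A$ over $\Fbar$ we put $\Gamma_B=\Gamma\cap B$ and $\omega(B)=[\Gamma:\Gamma_B]\deg B$. A divisor on $B$ has \emph{level} $m$ if it is effective and numerically equivalent to $m$ times a hyperplane section.\end{definition}

\begin{lemma}\label{lem:zero}Let $B\ne0$, and suppose that a divisor $G$ of level $m\ge1$ on $B$ contains a coset of $\Gamma_B$. Then there is an abelian subvariety $B'\subsetneq B$ with $\omega(B')\le m^g\omega(B)$.\end{lemma}
\begin{proof}The set $V=\bigcap_{\gamma\in\Gamma_B}(G+\gamma)$ is nonempty and stable under $\Gamma_B$. Its stabiliser $\bigcap_{v\in V}(V-v)$ is a proper closed subgroup of $B$ which contains $\Gamma_B$. It is an intersection of translates of $G$.

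If an irreducible variety $Y\subset B$ is not contained in a given translate of $G$, the components of the intersection have total degree at most $m\deg Y$. Cutting successively, we see that the components of the stabiliser have total degree at most $m^g\deg B$. Let $B'$ be its identity component. There are at least $[\Gamma_B:\Gamma_{B'}]$ components, each of degree $\deg B'$. Multiplying by $[\Gamma:\Gamma_B]$ gives the claim.\end{proof}

\begin{proposition}\label{prop:large}Put $\eta_d=(4g)^{-d}$ and assume that $\deg A<N^{\eta_g}$. Let $\phi(P)=P+t$ and let $\lambda_0,\lambda_1$ be linear forms over $\F_p$ with $\lambda_0(P)\ne0$. If $z=(\lambda_1/\lambda_0)(P)$ has degree $N$ over $\F_p$, then $\log_2\ord(z)\ge N^{\eta_g}$.\end{proposition}
\begin{proof}Note that $N>1$, so $z\ne0$. Choose $B$ of minimal dimension such that $\omega(B)<N^{\eta_{\dim B}}$. This inequality holds for $A$ and fails for $0$, so $B\ne0$. Put $T=N^{\eta_{\dim B}}$. Then $T>\deg B\ge3$, and $\omega(B')\ge T^{4g}$ for all $B'\subsetneq B$. Lemma \ref{lem:zero} shows:
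\begin{equation}\label{eq:level}\text{a divisor of level }m\text{ on }B\text{ which contains a coset of }\Gamma_B\text{ has }m>T^3.\end{equation}

Let $F$ be the restriction of $(\lambda_1/\lambda_0)\circ\tau_P$ to $B$. Then $\dv(F)=G_1-G_0$, where $G_0$ and $G_1$ have level $1$ and avoid $\Gamma_B$. For $at\in\Gamma_B$ we have $F(at)=z^{p^a}$. So $F$ is injective on $\Gamma_B$. Since $\#\Gamma_B>N/T\ge1$, it is not constant.

The divisor of $F$ has fewer than $2T$ components. Let $Y$ be one of them and let $j$ be the number of its distinct translates by $\Gamma_B$. The sum of $j$ suitable translates of $G_0$ or $G_1$ contains $Y+\Gamma_B$. Hence $j>T^3$ by \eqref{eq:level}.

Put $m=\lceil T\rceil$. As $2T(m-1)<T^3$, we can choose $\gamma_1,\dots,\gamma_m\in\Gamma_B$ successively such that $\tau_{\gamma_i}^*Y$ does not occur in $\dv(F\circ\tau_{\gamma_l})$ for any $l<i$. The functions $F_i=F\circ\tau_{\gamma_i}$ are then multiplicatively independent modulo constants.

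Suppose that $\ord(z)<2^m$. The values $F_i(0)$ are powers of $z$, so two different subsets of them have the same product. We obtain a nonconstant function $u=\prod_iF_i^{e_i}$ with $e_i\in\{0,\pm1\}$ and $u(0)=1$. For all $at\in\Gamma_B$ we have $u(at)=u(0)^{p^a}=1$. The polar divisor of $u$ is bounded by a sum $G$ of $m$ translates of $G_0$ or $G_1$. So $\dv(u-1)+G$ has level $m$ and contains $\Gamma_B$. This contradicts \eqref{eq:level}. Hence $\log_2\ord(z)\ge m\ge N^{\eta_g}$.\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unif}]If $p\le n^{1/4}$, Theorem \ref{thm:main} gives an element of order at least $2^{cn^{1/24}}$. So let $p>n^{1/4}$ and let $n$ be large.

By a theorem of DiPippo and Howe \cite[Theorem 1.4]{DH}, for large $p$ every integer within $p^{9/2}/4$ of $p^5$ is the number of rational points of an ordinary abelian variety of dimension $5$ over $\F_p$. Since $p^{9/2}>n^{9/8}$, one of these integers is a multiple of $n$. The corresponding Weil polynomial has at most five irreducible factors. So one of them, say $h$, satisfies $N=\gcd(n,h(1))\ge n^{1/5}$.

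By Lemma \ref{lem:cyclic} there is an abelian variety $A_0$ with Weil polynomial $h$ and a rational point of order $N$. By Zarhin's trick $A=(A_0\times A_0^\vee)^4$ has a principal polarisation \cite[Remark 16.12]{Mil}. It has dimension $g\le40$ and a rational point $t$ of order $N$.

Principally polarised abelian varieties of dimension $g$ with a linear rigidification are represented by a scheme of finite type over $\Z$ \cite[Proposition 7.3]{MFK}. The universal family is embedded in $\mathbb P^{6^g-1}$ with fibres of degree $6^gg!$. Every principally polarised abelian variety of dimension $g$ over $\F_p$ is its fibre at some $\F_p$-point. We embed $A$ in this way.

Let $\phi(P)=P+t$ and let $\lambda_0$ be a coordinate which does not vanish at $P$. The field of definition of $P$ is $\F_{p^N}$. So for each prime $l\mid N$, the forms $\lambda_1$ over $\F_p$ with $(\lambda_1/\lambda_0)(P)\in\F_{p^{N/l}}$ make up a proper subspace. There are at most $\log_2n<p$ such subspaces, so they do not cover all forms. Hence $(\lambda_1/\lambda_0)(P)$ has degree $N$ for some $\lambda_1$.

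The algorithm runs through all $g\le40$, all $\F_p$-points of the parameter scheme and all pairs of linear forms over $\F_p$. These are $p^{O(1)}$ cases. In each case it applies Lemma \ref{lem:compute} to $\lambda_1/\lambda_0$, with the coefficients of the forms as additional parameters. It stops when it finds a point $t$ of order $N\mid n$ with $N\ge n^{1/5}$ and a value $z$ of degree $N$. We have just seen that this happens. It then returns a conjugate of $z$ in the given model of $\F_{p^n}$.

For large $n$ we have $6^gg!<N^{\eta_g}$. So Proposition \ref{prop:large} gives $\log_2\ord(z)\ge n^{\eta/5}$ with $\eta=160^{-40}$, and the theorem holds with $\delta=\eta/6$.\end{proof}

\appendix
\section{Ordinary abelian varieties with a cyclic group of points}
Divisibility of $\#A(\F_Q)$ by $N$ does not give a point of order $N$ unless $N$ is squarefree. We therefore choose a particular variety in the isogeny class.

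Let $h$ be an irreducible ordinary Weil polynomial over $\F_Q$ and $\pi$ a root. Put $\bar\pi=Q/\pi$, $\mathcal K=\mathbb Q(\pi)$ and $\mathcal R=\Z[\pi,\bar\pi]$. A valuation $v$ above $p$ on $\overline{\mathbb Q}\subset\mathbb C$ defines the CM type
$$\Phi_v=\{\iota:\mathcal K\to\mathbb C\ :\ v(\iota(\pi))>0\}.$$
The next theorem is due to Deligne \cite{Del} and Howe \cite{How}. We use the formulation in \cite[Corollaries 4.4 and 4.7, Theorem 5.4]{Mar}.

\begin{theorem}\label{thm:DH}For each choice of $v$ there is an equivalence $I\mapsto A_I$ between the fractional $\mathcal R$-ideals and the abelian varieties over $\F_Q$ with Weil polynomial $h$. We have $A_I(\F_Q)\cong I/(1-\pi)I$. Let $I^\dagger$ denote the trace dual of $I$. The principal polarisations of $A_I$ correspond to the elements $\lambda\in\mathcal K$ such that $\lambda I=\bar I^\dagger$, $\bar\lambda=-\lambda$ and $\mathrm{Im}\,\iota(\lambda)>0$ for all $\iota\in\Phi_v$.\end{theorem}

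\begin{lemma}\label{lem:cyclic}The group $A_{\mathcal R}(\F_Q)$ is cyclic of order $h(1)$.\end{lemma}
\begin{proof}In the ring $\mathcal R/(1-\pi)\mathcal R$ we have $\pi=1$ and $\bar\pi=\pi\bar\pi=Q$. So this ring is a quotient of $\Z$. Every abelian variety with Weil polynomial $h$ has $h(1)$ rational points.\end{proof}

\begin{lemma}\label{lem:jac}Suppose that $h$ belongs to geometrically simple abelian surfaces. Then, for a suitable $v$, the surface $A_{\mathcal R}$ is the Jacobian of a curve of genus $2$ over $\F_Q$.\end{lemma}
\begin{proof}We first show that $\mathcal K$ is not biquadratic. If it were, $\Phi_v$ would be induced from an imaginary quadratic subfield $\mathcal K_0$. Let $\sigma$ generate $\mathrm{Gal}(\mathcal K/\mathcal K_0)$. Since $h$ is ordinary, $v(\iota(\pi))$ equals $v(Q)$ for $\iota\in\Phi_v$ and $0$ otherwise. So $\pi/\sigma(\pi)$ is a unit. All its conjugates have absolute value $1$, hence it is a root of unity. Thus a power of $\pi$ lies in $\mathcal K_0$. This contradicts geometric simplicity by \cite[Proposition 3]{HZ}.

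The Galois group of the normal closure of $\mathcal K$ is therefore cyclic of order $4$ or dihedral of order $8$. In both cases it contains an element which acts on the embeddings as a cycle $\iota_1\mapsto\iota_2\mapsto\bar\iota_1\mapsto\bar\iota_2\mapsto\iota_1$. This element permutes the four CM types transitively. Replacing $v$ by its conjugates, we see that every CM type has the form $\Phi_v$.

Let $\psi$ be the minimal polynomial of $\pi+\bar\pi$. Both extensions in $\Z\subset\Z[\pi+\bar\pi]\subset\mathcal R$ are monogenic and free of rank two. Hence $\mathcal R^\dagger=\lambda\mathcal R$, where
$$\lambda^{-1}=(\pi-\bar\pi)\,\psi'(\pi+\bar\pi).$$
We have $\bar{\mathcal R}=\mathcal R$ and $\bar\lambda=-\lambda$. Choose $v$ such that $\Phi_v=\{\iota:\mathrm{Im}\,\iota(\lambda)>0\}$. Then $A_{\mathcal R}$ has a principal polarisation by Theorem \ref{thm:DH}. By a theorem of Weil, a geometrically simple principally polarised abelian surface over $\F_Q$ is the Jacobian of a curve of genus $2$ over $\F_Q$; see \cite[Section 1]{HNR}.\end{proof}

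\end{document}
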